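\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=.9in]{geometry}

\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{i\partial\overline{\partial}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Mero}{Mero}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Linear bounds for integrable connections with bounded irregularity}
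\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an effective form, of optimal order, of Mochizuki's boundedness theorem. In any dimension, a meromorphic flat bundle of rank $r$ and pole order $N$ is generated away from its poles by sections of degree $O(r(N+1))$, and it is described by matrices of degree $O(r(N+1))$. As an application, every holonomic module of multiplicity $e$ over a Weyl algebra has a presentation of degree $O(e)$.
\end{abstract}

\section{Introduction}

\subsection{Effective boundedness}

\subsubsection{Meromorphic flat bundles with bounded irregularity}

Let $X$ be a smooth connected complex projective variety of dimension $n\geq1$, let $H$ be a simple normal crossing hypersurface, and put $U=X\setminus H$. A meromorphic flat bundle on $(X,H)$ is a coherent $\cO_X(*H)$-module $V$ with an integrable connection $\nabla$. A lattice of $V$ is a coherent $\cO_X$-submodule $\cL$ with $\cL(*H)=V$. It has \emph{pole order at most $N$} if
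\[
 \nabla\cL\subset\cL\otimes\Omega^1_X(\log H)(NH).
\]
For $r\geq1$ and $N\geq0$, we write $\Mero(X,H,r,N)$ for the class of those $V$ of rank at most $r$ which have such a lattice.

Mochizuki proved that this class is bounded \cite[Theorem 1.1]{M3}, answering a question of Esnault and Langer. His proof uses a Noetherian induction on resolutions of turning points, together with Maruyama's theorem, and it gives no estimate for the size of the parameter space. We obtain estimates which are linear in $r$ and in $N$. They concern the Deligne--Malgrange lattice $E\subset V$, a canonical reflexive lattice of pole order at most $N$ (see \S\ref{s:DM}).

\begin{thm}[\S\ref{s:end}]\label{t:gen}
Let $L$ be an ample line bundle such that $L(-H)$ is globally generated. There is a constant $C=C(X,H,L)$ with the following property. For every $V\in\Mero(X,H,r,N)$ and every $k\geq Cr(N+1)$, the sheaf $E\otimes L^k$ is generated by its global sections at every point of $U$.
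\end{thm}

No assumption is made on turning points, and $V$ need not be semisimple.

\subsubsection{An explicit parameter space}

A meromorphic flat bundle is determined by its localization along any larger hypersurface. For the purpose of parametrization we may therefore suppose that $H$ is ample.

\begin{thm}[\S\ref{s:end}]\label{t:pres}
Suppose that $H$ is ample. There is a positive integer $C=C(X,H)$ such that the following holds for every $V\in\Mero(X,H,r,N)$, with $d=Cr(N+1)$.
\begin{itemize}
\item There are $s_i\in H^0(X,E(dH))$ and $t_i\in H^0(X,E^\vee(dH))$, for $1\leq i\leq m$, such that $\sum s_i\otimes t_i=\id_V$. Here $m\leq r\,h^0(X,\cO_X(2dH))$.
\item There are $m\times m$ matrices $\Pi$ and $A$, with entries in $H^0(X,\cO_X(2dH))$ and $H^0(X,\Omega_X^1(\log H)((2d+N)H))$ respectively, such that $\Pi^2=\Pi$, $\Pi A=A$, and $V$ is isomorphic to the image of $\Pi$ in $\cO_X(*H)^m$ with the connection $v\mapsto\Pi\,dv+Av$.
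\end{itemize}
\end{thm}

The conditions $\Pi^2=\Pi$ and $\Pi A=A$, and the integrability of the connection, are polynomial equations in $(\Pi,A)$. They define an affine scheme in a vector space whose dimension is polynomial in $r$ and $N$. Its tautological family contains every member of $\Mero(X,H,r,N)$.

\subsubsection{A vanishing theorem}

Both theorems rest on an analytic estimate, whose most direct consequence is the following. Let $\pi:X'\to X$ be a resolution of the turning points of $V$, and let $E'$ be the Deligne--Malgrange lattice of $\pi^*V$. Put $E'(k)=E'\otimes\pi^*\cO_X(kH)$.

\begin{thm}[\S\ref{s:van}]\label{t:van}
Suppose that $H$ is ample. There is a positive integer $C_1=C_1(X,H)$ such that, for every $V\in\Mero(X,H,r,N)$ and every resolution $\pi$, the natural map
\[
 H^q\bigl(X',K_{X'}\otimes E'(k)\bigr)\longrightarrow
 H^q\bigl(X',K_{X'}\otimes E'(k+c)\bigr),\qquad c=(r-1)N+C_1r,
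\]
is zero for all $q\geq1$ and $k\geq0$.
\end{thm}

The order $r(N+1)$ in Theorems \ref{t:gen} and \ref{t:van} is optimal. On $\PP^n$, Theorem \ref{t:gen} can fail for all $k\leq\frac12(r-1)(N-1)-1$, even if $E$ is replaced by any other lattice of pole order at most $N$ and degree at most $0$. The coefficient of $(r-1)N$ in Theorem \ref{t:van} cannot be made smaller than $1/2$. A term linear in $r$ is needed even for $N=0$. These examples are in \S\ref{s:ex}.

\subsubsection{Holonomic modules over the Weyl algebra}

Let $A_n$ be the $n$-th complex Weyl algebra. Degrees and multiplicities refer to the Bernstein filtration.

\begin{cor}[\S\ref{s:weyl}]\label{c:weyl}
There is a constant $C_n$ such that every holonomic $A_n$-module of multiplicity $e$ has a presentation with at most $C_ne^{n+1}$ generators and with relations of degree at most $C_ne$. A set of holonomic $A_n$-modules occurs among the fibres of a single coherent family, over a base of finite type, if and only if the multiplicities are bounded.
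\end{cor}

In contrast with \cite[Theorem 1.5]{M3}, which concerns projective varieties, the characteristic variety is not fixed here.

\subsubsection{Related work}

Hu and Teyssier \cite{HT} obtained polynomial bounds for de Rham cohomology on surfaces, and for the degree of the turning locus in any dimension. Vanishing theorems for the complexes attached to tame harmonic bundles are due to Arapura \cite{A}, Deng and Hao \cite{DH}, and Wei \cite{W}, among others. Those theorems concern complexes built from a Higgs field or a connection, whereas Theorem \ref{t:van} concerns the coherent cohomology of a lattice. We use the same Bochner--Kodaira identity as \cite{DH}. Our main inputs are the resolution of turning points \cite{K,M1} and the theory of wild harmonic bundles \cite{M1,M2}. The boundedness theorems of \cite{M3} are not used.

\begin{rem}
We do not prove generation at the points of $H$, nor a linear bound for the Castelnuovo--Mumford regularity of $E$. We also leave open the exact coefficient of $(r-1)N$ in Theorem \ref{t:van}, which lies between $1/2$ and $1$.
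\end{rem}

\subsection{Outline of the proof}

Suppose that $V$ is simple. For $0<\lambda\leq1$, the $\lambda$-connection $\lambda\nabla$ has a harmonic metric $h_\lambda$. In the compact case, the limit $\lambda\to0$ is a variation of Hodge structure \cite{S2,CW}. We do not construct a limit. We only estimate $h_\lambda$ on the set $U_T$ where an equation of $H$ has size at least $e^{-T}$, taking $\lambda=e^{-(N+1)T}$.

In \S\ref{s:est} we show that $h_\lambda$ differs from $h_1$ by a factor of at most $\lambda^{-(r-1)}$, up to powers of $T$, and that its Higgs field is almost nilpotent on $U_T$. The first estimate uses simplicity in the manner of Uhlenbeck--Yau \cite{UY} and Simpson \cite{S1}. In \S\ref{s:L2} we solve the $\dbar$-equation for an almost nilpotent harmonic bundle, with a weight which is linear in $r$. In \S\ref{s:proofs} we let $T\to\infty$, and Serre duality converts the exponential rates into pole orders. Only these rates matter. Multiplicative constants may depend on $V$ in an arbitrary way, and for this reason no control of the resolution is needed.

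\section{Preliminaries}

\subsection{Deligne--Malgrange lattices}\label{s:DM}

Let $V\in\Mero(X,H,r,N)$. By \cite{K,M1}, there is a projective morphism $\pi:X'\to X$, with $X'$ smooth, which is an isomorphism over $U$, such that $H'=\pi^{-1}(H)$ has simple normal crossings and $\pi^*V$ is good. We call it a \emph{resolution} for $V$. It is also a resolution for every subquotient of $V$.

We use the following facts about the Deligne--Malgrange filtered bundle $\mathcal P_*$ of $\pi^*V$. See \cite[Chapters 2 and 14]{M1}, or \cite[\S3.1, \S4.4, \S5.4.1]{M3}.
\begin{itemize}
\item The lattice $E'=\mathcal P_0$ is locally free. It is normalized by the condition that the residues have eigenvalues with real part in $[0,1)$. Its formation is exact in $V$.
\item The parabolic $c_1$ and $\mathrm{ch}_2$ numbers of $\mathcal P_*$ vanish.
\item The reflexive lattice $E=(\pi_*E')^{\vee\vee}$ is independent of $\pi$. It is the canonical lattice of Malgrange \cite{Ma}, and its degree is at most $0$.
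\item Along each component of $H$, the irregular values of $V$ have poles of order at most $N$. The lattice $E$ has pole order at most $N$.
\end{itemize}

\subsection{K\"ahler metrics}

From now until the end of \S\ref{s:diag}, we assume that $H$ is ample. The letter $C$ denotes constants which depend only on $(X,H)$ and on auxiliary choices made on $X$. The letter $B$ denotes constants which may also depend on $V$, on $\pi$ and on other fixed data, \emph{but not on $\lambda$ or $T$}. Both may change from line to line. We always take $T\geq2$.

Let $\sigma_i$ be the canonical sections for the components of $H$. Choose Hermitian metrics with $|\sigma_i|\leq e^{-1}$ such that $\rho=-\sum\log|\sigma_i|$ is a potential on $U$ of a K\"ahler form $\omega_0=\ddbar\rho$ on $X$. Put
\[
 U_T=\{\rho<T\},\qquad
 \varphi_P=A_0\rho-\sum\log(-\log|\sigma_i|),\qquad \omega_P=\ddbar\varphi_P .
\]
For $A_0$ large, we have $0\leq\varphi_P\leq A_0\rho$ and $\omega_P\geq\omega_0$. Moreover $\omega_P$ is a metric of Poincar\'e type with bounded curvature tensor \cite{Ko}.

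Some effective $\pi$-exceptional divisor is relatively anti-ample. Hence there is an ample divisor $\sum a_jH'_j$ with all $a_j>0$, where the $H_j'$ are the components of $H'$. We choose metrics with $|\sigma_j'|\leq e^{-1}$ such that $\varphi'=-\sum a_j\log|\sigma'_j|$ is a potential of a K\"ahler form $\omega'$ on $X'$. Put
\[
 \ell'=\sum\log(-\log|\sigma'_j|),\qquad \Phi=A'\varphi'-\ell',\qquad \omega_P'=\ddbar\Phi .
\]
For $A'$ large, $\omega'_P$ is of Poincar\'e type on $(X',H')$. We have $0\leq\varphi'\leq B\rho$ and $0\leq\ell'\leq B(1+\log\rho)$.

\subsection{Harmonic metrics}\label{s:harm}

Suppose that $V$ is simple. Then $(\mathcal P_*,\lambda\nabla)$ is a stable good filtered $\lambda$-flat bundle with vanishing Chern numbers. By \cite[Theorem 1.1]{M2}, for each $\lambda\in(0,1]$ there is a good wild harmonic bundle $(V|_U,\dbar_\lambda,\theta_\lambda,h_\lambda)$ such that $h_\lambda$ is adapted to $\mathcal P_*$ and
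\begin{equation}\label{e:lambda}
 \dbar_V=\dbar_\lambda+\lambda\theta_\lambda^\dagger,\qquad
 \nabla^{1,0}=\partial_\lambda+\lambda^{-1}\theta_\lambda .
\end{equation}
Here $\partial_\lambda+\dbar_\lambda$ is the Chern connection of $(\dbar_\lambda,h_\lambda)$. We write $|\cdot|_\lambda$ for the norm of $h_\lambda$, and we fix a smooth metric $|\cdot|_\sm$ on $E'$. The norm estimates for acceptable bundles and the wild version of Simpson's main estimate \cite[\S21.3, \S7.2]{M1} give the following.
\begin{itemize}
\item[(H1)] For fixed $\lambda$ and $\delta>0$, the metrics $h_\lambda$ and $h_1$ are mutually bounded up to the factor $e^{\delta\rho}$.
\item[(H2)] $B^{-1}e^{-2\rho}|v|_\sm\leq|v|_1\leq Be^{2\rho}|v|_\sm$.
\item[(H3)] $[\theta_1,\theta_1^\dagger]$ is bounded with respect to $h_1$ and $\omega_P'$.
\item[(H4)] Near each point of $H$ outside a subset of codimension two in $X$, we have $|\theta_1(\xi)|=O(e^{N\rho})$ for every logarithmic vector field $\xi$.
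\end{itemize}

\begin{lem}\label{l:psh}
For local holomorphic vector fields $\xi_1,\ldots,\xi_j$, the function $\log|\theta_\lambda(\xi_1)\cdots\theta_\lambda(\xi_j)|_\lambda$ is plurisubharmonic. The estimate in {\rm(H4)} holds near every point of $H$.
\end{lem}

\begin{proof}
The product $P$ is $\dbar_\lambda$-holomorphic and commutes with $\theta_\lambda$. On a holomorphic curve with coordinate $x$, put $\theta=\theta_\lambda(\partial_x)$. The Hitchin equation gives
\[
 \partial_{\bar x}\partial_x|P|^2=|\partial_{\lambda,x}P|^2+|[\theta^*,P]|^2-|[\theta,P]|^2\geq|\partial_{\lambda,x}P|^2 ,
\]
which proves the first claim. If $H=\{z_1\cdots z_l=0\}$ in a chart, then $\log|\theta_1(\xi)|+N\log|z_1\cdots z_l|$ is plurisubharmonic. By (H4) it extends across $H$ outside a set of codimension two. It therefore extends across that set as well.
\end{proof}

For any metric $h$ on a flat bundle, put $\psi_h=\nabla^{1,0}-\partial_h$, where $\partial_h+\dbar_V$ is the Chern connection. Work on a holomorphic curve with coordinate $x$, and write $\psi$ for $\psi_h(\partial_x)$. A flat section $w$ satisfies
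\begin{equation}\label{e:flat}
 \partial_x|w|^2=-\langle\psi w,w\rangle,\qquad
 \partial_{\bar x}\partial_x|w|^2=|\psi w|^2-\langle(\partial_{\bar x}\psi)w,w\rangle .
\end{equation}
For $h=h_\lambda$, the equations \eqref{e:lambda} give
\begin{equation}\label{e:psi}
 \psi_\lambda=(\lambda+\lambda^{-1})\theta_\lambda,\qquad
 \partial_{\bar x}\psi=\kappa[\psi^*,\psi],\qquad
 \kappa=\frac{\lambda^2}{1+\lambda^2}\in\Bigl[\frac{\lambda^2}2,\frac12\Bigr].
\end{equation}
In this case
\begin{equation}\label{e:sub}
 \partial_{\bar x}\partial_x|w|^2=(1-\kappa)|\psi w|^2+\kappa|\psi^*w|^2 .
\end{equation}
In particular $\log|w|_\lambda$ is plurisubharmonic. The same formulas hold on the exterior powers of $V$.

\section{Estimates of the harmonic metrics for small $\lambda$}\label{s:est}

\subsection{Statement}

\begin{prop}\label{p:est}
Let $V\in\Mero(X,H,r,N)$ be simple of rank $r$, and let $\lambda=e^{-(N+1)T}$. After multiplying $h_\lambda$ by a positive constant, the following hold on $U_T$.
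\begin{enumerate}
\item $T^{-B}\lambda^{r-1}|v|_1\leq|v|_\lambda\leq T^B|v|_1$.
\item For tangent vectors $\xi_j$ of $\omega_P$-length at most $1$,
\[
 |\theta_\lambda(\xi_1)|_\lambda\leq T^B,\qquad
 |\theta_\lambda(\xi_1)\cdots\theta_\lambda(\xi_r)|_\lambda\leq T^Be^{-T}.
\]
\end{enumerate}
\end{prop}

The two parts are proved in \S\ref{s:gap} and \S\ref{s:higgs}.

\subsection{Quasi-plurisubharmonic functions}

Let $a_1\geq\cdots\geq a_r>0$ be the singular values of the identity $(V,h_1)\to(V,h_\lambda)$. For $1\leq p\leq r$, regard the identity $w_p$ of $\bigwedge^pV$ as a flat section of
\[
 \Hom\Bigl(\textstyle(\bigwedge^pV,h_1),(\bigwedge^pV,h_\lambda)\Bigr).
\]
Put $u_p=\log|w_p|^2$ and $u_0=0$. Then $e^{u_p}$ is the $p$-th elementary symmetric function of the $a_i^2$.

Fix a tangent vector $\xi=\partial_x$ as above. The operator $\psi$ of this bundle is $\Psi w=\psi_\lambda w-w\psi_1$, and its adjoint is $\Psi^*w=\psi_\lambda^*w-w\psi_1^*$. By \eqref{e:psi} and (H3),
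\[
 \bigl|\partial_{\bar x}\Psi-\kappa[\Psi^*,\Psi]\bigr|\leq B|\xi|^2_{\omega_P'} .
\]
Write $(\cdot)^\perp$ for the component orthogonal to $w_p$. From \eqref{e:flat} we get a constant $B_1$, independent of $\lambda$, such that
\begin{equation}\label{e:key}
 \partial_{\bar x}\partial_x(u_p+B_1\Phi)\ \geq\
 \frac{(1-\kappa)|(\Psi w_p)^\perp|^2+\kappa|(\Psi^*w_p)^\perp|^2}{|w_p|^2}.
\end{equation}
Thus $u_p-B_1\ell'$ is $B_1A'\omega'$-plurisubharmonic on $U$. By (H1) it grows more slowly than any positive multiple of $\rho$. It therefore extends to a $B_1A'\omega'$-plurisubharmonic function on $X'$. Let $c_p=c_p(\lambda)$ be its supremum, and put $c_0=0$. The compactness theorem for normalized quasi-plurisubharmonic functions gives:
\begin{equation}\label{e:cpt}
 u_p-c_p\leq B_1\ell',\qquad\text{and the family $(u_p-c_p)_{0<\lambda\leq1}$ is relatively compact in $L^1(X')$.}
\end{equation}
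The function $u_r$ is pluriharmonic, because both determinant metrics are flat. By (H1) it is constant. Since $\ell'\geq0$, we have $u_r\geq c_r$.

\subsection{Gaps between the singular values}\label{s:gap}

\begin{lem}\label{l:gap}
For $0<p<r$ and $0<\lambda\leq1$, we have $e^{c_{p-1}+c_{p+1}-2c_p}\geq B^{-1}\lambda^2$.
\end{lem}

\begin{proof}
Let $\gamma$ be the left-hand side. Suppose that $\gamma/\kappa\to0$ along a sequence of values of $\lambda$. We construct a flat algebraic subbundle of $V^\vee|_U$ of rank $p$, which contradicts simplicity.

Consider the metrics $G=e^{-c_p}\bigwedge^ph_\lambda$. On a small ball in $U$, write them as matrices in a flat frame. They are locally bounded by \eqref{e:cpt}. The product of the two largest eigenvalues of $G$ with respect to $h_1$ is
\[
 e^{-2c_p}(a_1\cdots a_{p-1})^2(a_1\cdots a_{p+1})^2\leq e^{u_{p-1}+u_{p+1}-2c_p}.
\]
Hence $|\bigwedge^2G|\leq B\gamma$ locally. Sum \eqref{e:sub} over the frame and integrate against a cut-off function. For each coordinate $x$ we get, on a smaller ball,
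\[
 \int(1-\kappa)|G^{-1/2}\partial_xG|^2+\kappa|G^{-1/2}\partial_{\bar x}G|^2\leq B .
\]
Since $\partial_{\bar x}G=(\partial_xG)^*$, the first term shows that the $G$ are bounded in $W^{1,2}_{\rm loc}$. For constant vectors $a,b$ and a real coordinate $t$, we have
\[
 |Ga\wedge(\partial_tG)b|\leq\bigl|\textstyle\bigwedge^2G^{1/2}\bigr|\,|G^{1/2}a|\,|G^{-1/2}(\partial_tG)b| .
\]
The square of the $L^2$-norm of the left-hand side is therefore at most $B\gamma/\kappa$, which tends to $0$.

Pass to a subsequence which converges on $U$ to a semipositive form $G_\infty$, weakly in $W^{1,2}_{\rm loc}$, strongly in $L^2_{\rm loc}$, and almost everywhere. Then
\[
 \textstyle\bigwedge^2G_\infty=0,\qquad G_\infty a\wedge(\partial_tG_\infty)b=0 .
\]
The functions $\log\tr G$ are plurisubharmonic, and they are bounded in $L^1_{\rm loc}$ by \eqref{e:cpt}. So $f=\log\tr G_\infty$ agrees almost everywhere with a plurisubharmonic function, and in particular lies in $W^{1,1}_{\rm loc}$.

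The matrix $\tau=e^{-f}G_\infty$ is an orthogonal projection of rank one. It is absolutely continuous on almost every line parallel to a real axis, and it satisfies $(1-\tau)\partial_t\tau=0$. Taking adjoints, and using $\tau(\partial_t\tau)\tau=0$, we get $\partial_t\tau=0$. Hence $\tau$ is constant. This means that locally
\[
 G_\infty(w)=e^f|\zeta(w)|^2
\]
for a nonzero flat section $\zeta$ of $\bigwedge^pV^\vee$. These sections span a flat line subbundle $\mathcal Z$ on $U$. It consists of decomposable vectors, since the top eigenvector of each $G$ is decomposable.

It remains to see that $\mathcal Z$ is algebraic. The rule $|\zeta|^2=e^{-f}$ defines a singular metric on $\mathcal Z$ with semipositive curvature. On the Stein manifold $U$, the H\"ormander--Bombieri theorem \cite[Chapter VIII]{D} gives a nonzero holomorphic section $s$ of $K_U\otimes\mathcal Z$ with $\int|s|^2e^{-B\rho}<\infty$ for some $B$. Let $w$ be an algebraic section of $\bigwedge^pV$ on $U$. Then $|s(w)|^2=|s|^2G_\infty(w)$, and $G_\infty(w)$ is at most a power of $e^\rho$ by \eqref{e:cpt} and (H2). So the holomorphic $n$-form $s(w)$ is meromorphic on $X$. Hence $s$ is algebraic, and so is $\mathcal Z$.
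\end{proof}

We now prove Proposition \ref{p:est}(1). Normalize $h_\lambda$ by $c_1=0$. By Lemma \ref{l:gap}, each difference $c_{p+1}-c_p$ is at least the preceding one plus $2\log\lambda-B$. Hence $c_r-c_{r-1}\geq2(r-1)\log\lambda-B$. By \eqref{e:cpt},
\[
 a_1^2\leq e^{u_1}\leq e^{B_1\ell'},\qquad
 a_r^{-2}\leq e^{u_{r-1}-u_r}\leq B\lambda^{-2(r-1)}e^{B_1\ell'} .
\]
Since $e^{B_1\ell'}\leq T^B$ on $U_T$, the claim follows. \qed

\subsection{Almost nilpotency of the Higgs field}\label{s:higgs}

We prove Proposition \ref{p:est}(2). Cover $X$ by finitely many charts in which $H=\{z_1\cdots z_l=0\}$, and use the coordinates
\[
 y=(\log z_1,\ldots,\log z_l,z_{l+1},\ldots,z_n).
\]
Each point of $U_T$ is the centre of a $y$-ball $Q$ of fixed radius, on which $\rho\leq T+C$. We shall shrink $Q$ finitely many times by fixed factors. Integrals are taken for the Lebesgue measure in $y$, and $\xi$, $\xi_j$ denote coordinate fields $\partial/\partial y_a$.

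\paragraph{Integral estimates.}
The function $\widetilde u_p=u_p-c_p+B_1\Phi$ is plurisubharmonic on $U$ and bounded above by $B\rho$. So $\widetilde u_p-B\rho$ extends to a nonpositive $B\omega_0$-plurisubharmonic function on $X$. It is bounded in $L^1(X)$ by \eqref{e:cpt}. In a chart, add a smooth potential to obtain a nonpositive plurisubharmonic function. Its mean over the torus $\{|z_a|=e^{t_a}\}$ is convex and increasing in $(t_a)$, so it is at least $-B(1+\sum|t_a|)$. It follows that $\int_Q|\widetilde u_p|\leq BT$.

We also have $|\Phi|\leq BT$ on $Q$. The $L^1$-norm of a plurisubharmonic function controls, on a smaller ball, both the mass of its Laplacian and the $L^1$-norm of its gradient. Apply this to $\widetilde u_p$ and to $\Phi$. Then $|\xi u_p|$ and the right-hand side of \eqref{e:key} both have integral at most $BT$. By \eqref{e:flat}, the components of $\Psi w_p$ and $\Psi^*w_p$ along $w_p$ have norm $|\xi u_p|\,|w_p|$. Therefore
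\begin{equation}\label{e:L1}
 \int_Q\frac{|\Psi w_p|}{|w_p|}\leq BT,\qquad
 \int_Q\frac{|\Psi^*w_p|}{|w_p|}\leq\frac{BT}\lambda .
\end{equation}

\paragraph{Triangular form.}
At a point of $Q$, choose an $h_1$-orthonormal basis $e_i$ which is $h_\lambda$-orthogonal, with $|e_i|_\lambda=a_i$. Let $(m_{ij})$ be the matrix of $\psi_\lambda(\xi)$ in the basis $e_i/a_i$. In the induced orthonormal bases, $w_p$ is diagonal with entries $a_J=\prod_{j\in J}a_j$. The largest is $a_I$ for $I=\{1,\ldots,p\}$, and $|w_p|\leq Ba_I$. The $(J,I)$-entry of $\Psi w_p$ is
\[
 (\psi_\lambda)_{JI}\,a_I-a_J\,(\psi_1)_{JI}.
\]
We have $(\psi_\lambda)_{II}=\sum_{i\leq p}m_{ii}$. For $J=(I\setminus\{i\})\cup\{j\}$ with $i\leq p<j$, we have $(\psi_\lambda)_{JI}=\pm m_{ji}$. Letting $p$ vary, and treating $\Psi^*$ in the same way, we obtain for $i\leq j$
\[
 |m_{ji}|\leq B\Bigl(|\psi_1(\xi)|+\sum_p\frac{|\Psi w_p|}{|w_p|}\Bigr),\qquad
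 |m_{ij}|\leq B\Bigl(|\psi_1(\xi)|+\sum_p\frac{|\Psi^*w_p|}{|w_p|}\Bigr).
\]
Write $\theta_\lambda(\xi)=\theta^+(\xi)+\theta^-(\xi)$, with $\theta^+$ strictly upper triangular and $\theta^-$ lower triangular. Recall that $\theta_\lambda=\lambda(1+\lambda^2)^{-1}\psi_\lambda$, and that $|\psi_1(\xi)|\leq Be^{NT}$ by Lemma \ref{l:psh}. Since $\lambda=e^{-(N+1)T}$, the estimates \eqref{e:L1} give
\[
 \int_Q|\theta^+(\xi)|\leq BT,\qquad\int_Q|\theta^-(\xi)|\leq BTe^{-T}.
\]

By Lemma \ref{l:psh} and the mean value inequality, $|\theta_\lambda(\xi)|\leq BT$ on a smaller ball. The same bound then holds for $\theta^\pm(\xi)$. The basis does not depend on $\xi$, so $\theta^+(\xi_1)\cdots\theta^+(\xi_r)=0$. Hence
\[
 |\theta_\lambda(\xi_1)\cdots\theta_\lambda(\xi_r)|\leq BT^{r-1}\sum_j|\theta^-(\xi_j)| .
\]
Using Lemma \ref{l:psh} and the mean value inequality again, we see that the left-hand side is at most $BT^re^{-T}$ at the centre of $Q$. Finally, the $y$-components of an $\omega_P$-unit vector are at most $CT$. This proves Proposition \ref{p:est}. \qed

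\section{The $\dbar$-equation on sublevel sets}\label{s:L2}

\subsection{Almost nilpotent harmonic bundles}

Let $\omega=\ddbar\varphi$ be a complete K\"ahler metric on $U_T$ with $\omega\geq\omega_P$. Let $(G,\dbar_G,\theta,h)$ be a harmonic bundle on $U_T$. Let $\alpha$ be a smooth $\End(G)$-valued $(0,1)$-form such that $\dbar_\alpha=\dbar_G+\alpha$ has square zero. Suppose that, for some integer $m\geq1$ and some $M\geq1$,
\[
 |\theta(\xi_1)|\leq M,\qquad|\theta(\xi_1)\cdots\theta(\xi_m)|\leq\varepsilon,\qquad|\alpha(\bar\xi_1)|\leq\varepsilon
\]
for all $\omega_P$-unit vectors $\xi_j$. We take $L^2$-norms with respect to $\omega$ and $he^{-b\varphi}$.

\begin{prop}\label{p:L2}
There are a constant $C_0=C_0(X,H)$, and a constant $B_0$ depending only on $n$, $m$ and the rank of $G$, such that the following holds whenever $b\geq C_0m$ and $B_0M^m\varepsilon\leq1/2$. For $q\geq1$, every smooth $\dbar_\alpha$-closed $G$-valued $(n,q)$-form $f$ of finite norm can be written as $f=\dbar_\alpha u$, with $u$ smooth and $\|u\|\leq2B_0M^m\|f\|$.
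\end{prop}

\begin{proof}
The idea is to realize the Dolbeault complex of $G$, up to a small error, as a retract of a Higgs complex.

\emph{An auxiliary Higgs bundle.} Let $S_1=\cO_U\,e\oplus TU$. Give it the orthogonal sum metric, with $|e|=1$ and $\omega_P$ on $TU$. Define a Higgs field by $\theta_{S_1}(\xi)e=\xi$ and $\theta_{S_1}(\xi)TU=0$. Put $S=\Sym^{m-1}S_1$.

For a Higgs bundle with a metric, put $D''=\dbar+\theta$, $D'=\partial+\theta^\dagger$ and $\cR=D'D''+D''D'$. For $G$ we have $\cR=0$. For $S_1$, the form $\cR$ has type $(1,1)$ because $\omega_P$ is K\"ahler. It is bounded with respect to $\omega_P$ because $\omega_P$ has bounded curvature. It acts on $S$ as a derivation, so $\cR_S$ has operator norm at most $Cm$ with respect to $\omega_P$, and hence with respect to $\omega$.

On $G\otimes S$ with the weight $e^{-b\varphi}$, we have $i\cR=b\omega+i\cR_S$. The K\"ahler identities for Higgs bundles \cite[\S3]{S1} give $\Delta''=\Delta'+[i\cR,\Lambda]$. On forms of total degree $j$ we have $[\omega,\Lambda]=j-n$. If $C_0$ is large enough, it follows that
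\[
 \|D''v\|^2+\|D''^*v\|^2\geq\|v\|^2
\]
for compactly supported $v$ of total degree $j>n$. The metric $\omega$ is complete and the Higgs field is bounded, so the inequality extends to the intersection of the domains. Thus in degrees $j>n$ the operator $R=D''^*(\Delta'')^{-1}$ has norm at most $1$, and $D''R+RD''=\id$ on the domain of $D''$.

\emph{The retraction.} For a $G$-valued $(n,q)$-form $f$, put $\iota f=f\otimes e^{m-1}$. Then $D''\iota=\iota\dbar_G$. Define a holomorphic map $\mu:G\otimes S\to G$ by
\[
 \mu\bigl(g\otimes e^{m-1-j}\xi_1\cdots\xi_j\bigr)=(-1)^j\frac{(m-1-j)!}{(m-1)!}\,\theta(\xi_1)\cdots\theta(\xi_j)g .
\]
It is well defined because the $\theta(\xi)$ commute. The composite $\mu\circ\theta_{G\otimes S}(\xi)$ vanishes on the summands with $j<m-1$. On the last summand it is a multiple of a product of $m$ factors $\theta(\cdot)$, so its norm is $O(\varepsilon)$. Here and below the implied constants depend only on $n$, $m$ and the rank of $G$.

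Let $\pr$ take the component of type $(n,*)$ and then apply $\mu$. We have
\[
 \pr\circ\iota=\id,\qquad\|\pr\|=O(M^{m-1}),\qquad\pr\circ D''=\dbar_G\circ\pr+O(\varepsilon).
\]
Hence $P=\pr\circ R\circ\iota$ satisfies $\dbar_GP+P\dbar_G=\id+O(\varepsilon)$ on $(n,q)$-forms in the domain of $\dbar_G$, for $q\geq1$. It follows that $\dbar_\alpha P+P\dbar_\alpha=\id+K$, with $\|K\|\leq B_0M^m\varepsilon\leq1/2$ and $\|P\|\leq B_0M^m$.

If $f$ is $\dbar_\alpha$-closed, then so is $Kf=\dbar_\alpha Pf-f$. Therefore $u=P(\id+K)^{-1}f$ solves $\dbar_\alpha u=f$, with the required bound. The solution of least norm is smooth by elliptic regularity.
\end{proof}

\subsection{Application to $V$ and to $V\boxtimes V^\vee$}

Let $V$ be simple of rank $r$. We treat two situations at once:
\[
\begin{array}{c|ccccc}
 & Y & D & W' & m & g\\ \hline
 \text{(I)} & X & H & E' & r & (r-1)(N+1)\\
 \text{(II)} & X\times X & H\times X+X\times H & E'\boxtimes E'^\vee & 2r-1 & 2(r-1)(N+1)
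\end{array}
\]
The bundle $W'$ lives on $Y'=X'$ or $Y'=X'\times X'$. We write $W'(k)$ for its twist by the pull-back of $\cO_Y(kD)$. In case (II), the functions $\rho$, $\varphi_P$ and $\varphi'$ are the sums of the corresponding functions on the two factors. Put $\nu=\dim Y$ and $Y_T=\{\rho<T\}$.

Let $\lambda=e^{-(N+1)T}$, and let $h$ be the metric on $W'|_{Y_T}$ induced by $h_\lambda$. It is the metric of a harmonic bundle, whose holomorphic structure differs from that of $W'$ by $\alpha=\lambda\theta^\dagger$. In case (II), each term of a product of $2r-1$ Higgs operators contains at least $r$ factors from one of the two sides. So in both cases Proposition \ref{p:est} gives the bounds required in \S4.1, with $M=T^B$ and $\varepsilon=T^Be^{-T}$. After rescaling $h$ by a constant, Proposition \ref{p:est} and (H2) also give
\begin{equation}\label{e:cmp}
 B^{-1}e^{-(g+3)T}|v|_\sm\leq|v|_h\leq Be^{3T}|v|_\sm\qquad\text{on }Y_T .
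\end{equation}

Fix $\eta>0$ with $\eta\varphi'\leq\rho$, and put
\[
 \varphi=\varphi_P+\eta\varphi'-\log(T-\rho),\qquad\omega=\ddbar\varphi,\qquad b=C_0m .
\]
Here $C_0$ is the constant of Proposition \ref{p:L2} for $(Y,D)$. The metric $\omega$ is complete on $Y_T$, and $\omega\geq\omega_P+\eta\omega'$. Let $\|\cdot\|_T$ be the $L^2$-norm on $Y_T$ for $\omega$ and $he^{-b\varphi}$. Fix a smooth function $\chi$ on $\mathbb R$, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$, and put $\chi_T=\chi(\rho-T)$.

\begin{lem}\label{l:three}
For $T$ large, the following hold for smooth $W'$-valued forms on $Y_T$.
\begin{enumerate}
\item Every $\dbar$-closed $(\nu,q)$-form $f$ of finite norm, with $q\geq1$, is $\dbar u$ for a smooth $u$ with $\|u\|_T\leq T^B\|f\|_T$.
\item Every $(\nu,q)$-form $f$ satisfies $\|f\|_T\leq Be^{4T}\sup_{Y_T}|f|_{\sm,\omega'}$.
\item Let $\beta$ be a fixed $(0,\nu-q)$-form on $Y'$ with values in the dual of $W'(c)$, smooth near the boundary divisor. Then every $(\nu,q-1)$-form $u$ satisfies
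\[
 \Bigl|\int\dbar\chi_T\wedge u\wedge\beta\Bigr|\leq Be^{(g+Cr-c)T}\|u\|_T .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is Proposition \ref{p:L2}.

For a $(\nu,q)$-form, the density $|f|^2_\omega\,dV_\omega$ decreases when the metric increases. We have $\omega\geq\eta\omega'$ and $e^{-b\varphi}\leq T^b$. With \eqref{e:cmp}, this gives (2).

On $Y_{T-1}$ we have $\varphi\leq CT$ and $\omega\leq Be^{2T}\omega'$. So the $\omega$-volume of $Y_{T-1}$ is at most $Be^{2\nu T}$, and \eqref{e:cmp} gives
\[
 \int_{Y_{T-1}}|u|^2_{\sm,\omega}\,dV_\omega\leq Be^{2(g+Cr)T}\|u\|_T^2 .
\]
On the support of $\dbar\chi_T$ we have $|\dbar\chi_T\wedge\beta|_{\sm,\omega}\leq Be^{(1-c)T}$. Now (3) follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

\subsection{Proof of Theorem \ref{t:van}}\label{s:van}

Suppose first that $V$ is simple of rank $r$, and use case (I). Let $f$ be a smooth $\dbar$-closed $(n,q)$-form on $X'$ with values in $E'(k)$. Let $\beta$ be a smooth $\dbar$-closed $(0,n-q)$-form with values in the dual of $E'(k+c)$. By Serre duality, it is enough to show that $\int f\wedge\beta=0$.

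On $U_T$ we have $|f|_{\sm,\omega'}\leq Be^{kT}$. By Lemma \ref{l:three}(1) and (2), we can write $f=\dbar u_T$ on $U_T$, with $\|u_T\|_T\leq Be^{(k+5)T}$. Stokes' formula and Lemma \ref{l:three}(3) give
\[
 \Bigl|\int\chi_Tf\wedge\beta\Bigr|=\Bigl|\int\dbar\chi_T\wedge u_T\wedge\beta\Bigr|\leq Be^{(g+Cr+5-c)T}.
\]
Here $g=(r-1)(N+1)$. If $c=(r-1)N+C_1r$ with $C_1$ large enough, the right-hand side tends to $0$ as $T\to\infty$. The left-hand side tends to $|\int f\wedge\beta|$. This proves the simple case.

In general, let $0\to V_1\to V\to V_2\to0$ be exact. Then $0\to E'_1\to E'\to E'_2\to0$ is exact on $X'$. If the assertion holds for $V_i$ with the shift $c^{(i)}$, then the long exact cohomology sequence shows that it holds for $V$ with the shift $c^{(1)}+c^{(2)}$. Induction on the length finishes the proof. \qed

\subsection{Extension from the diagonal}\label{s:diag}

For $a,b\geq0$, put
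\[
 \cA_a(V)=H^0\bigl(X',K_{X'}\otimes E'(a)\bigr),\qquad
 \cB_b(V)=H^0\bigl(X,K_X^{-1}\otimes E^\vee(bH)\bigr).
\]
Since $\pi$ is an isomorphism outside a set of codimension two in $X$, we have $\cA_a(V)\subset H^0(X,K_X\otimes E(aH))$. A \emph{dual system of size $d$} is a finite expression $\id_V=\sum s_i\otimes t_i$, with $s_i\in\cA_{a_i}(V)$, $t_i\in\cB_{b_i}(V)$ and $a_i+b_i\leq d$.

\begin{prop}\label{p:dual}
Every $V\in\Mero(X,H,r,N)$ has a dual system of size $Cr(N+1)$.
\end{prop}

\subsubsection{The simple case}

We use case (II), so that $\nu=2n$. Let $\Delta\subset Y$ be the diagonal. Fix $a=a(X,H)$, sections $F_1,\ldots,F_J$ of $\cO_Y(aD)$ which generate the ideal of $\Delta$, and finitely many sections $\Omega$ which generate $K_Y(aD)$. We regard the $F_j$ as functions on $U\times U$. Their Euclidean norm satisfies $|F(x,y)|\geq C^{-1}\operatorname{dist}_{\omega_0}(x,y)$. Fix one of the sections $\Omega$.

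\paragraph{Extension to a tube.}
Put $\delta=e^{-(N+3)T}$, with $T$ large. If $(x,y)\in Y_T$ and $|F(x,y)|<\delta$, then the shortest geodesic from $y$ to $x$ lies in $U_{T+1}$. On that set $|\psi_1|_{\omega_0}\leq Be^{(N+1)T}$ by Lemma \ref{l:psh}. By \eqref{e:flat}, parallel transport along the geodesic has $h_1$-norm at most $2$. It defines a holomorphic section $\mathsf P$ of $V\boxtimes V^\vee$ on $Y_T\cap\{|F|<\delta\}$, equal to the identity on $\Delta$.

Let $f_0$ be the product of $\mathsf P\otimes\Omega$ with a fixed cut-off function of $|F|^2/\delta^2$, which is $1$ for $|F|\leq\delta/4$ and $0$ for $|F|\geq\delta/2$.

\paragraph{Extension to $Y_T$.}
We apply H\"ormander's Koszul complex method \cite{Ho}. Consider forms with coefficients in $\bigwedge^\bullet\C^J$. Let $\iota_F$ be contraction with $F$, which commutes with $\dbar$, and let $\Gamma=|F|^{-2}\sum\overline F_je_j$. Define
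\[
 f_{j+1}=\Gamma\wedge\dbar f_j\qquad(j\geq0).
\]
For $j\geq1$, the $(\nu,j)$-form $f_j$ is smooth on $Y_T$ and supported in $\{\delta/4\leq|F|\leq\delta/2\}$. By induction, $\iota_Ff_{j+1}=\dbar f_j$. The operator $\dbar$ acts only on the cut-off function and on $\Gamma$. So (H2) and Lemma \ref{l:three}(2) give $\|f_j\|_T\leq Be^{C(N+1)T}$ for all $j\geq0$.

Put $v_{\nu+1}=0$. For $j=\nu,\ldots,1$, use Lemma \ref{l:three}(1) to solve successively
\[
 \dbar v_j=f_j-\iota_Fv_{j+1},
\]
with $v_j$ smooth. The right-hand side is closed at each step. Each step multiplies the norms by at most $T^Be^{CT}$. Then $s_T=f_0-\iota_Fv_1$ is a holomorphic section of $K_Y\otimes W'$ on $Y_T$, and
\begin{equation}\label{e:sT}
 s_T|_\Delta=\id\otimes\,\Omega|_\Delta,\qquad\|s_T\|_T\leq Be^{C(N+1)T}.
\end{equation}

\paragraph{Algebraic extension.}
Let $\Sigma=H^0(Y',K_{Y'}\otimes W'(c))$, where $c=C_2r(N+1)$ and $C_2=C_2(X,H)$ is a large integer. We claim that $\id\otimes\,\Omega|_\Delta$ is the restriction to $\Delta\cap(U\times U)$ of an element of $\Sigma$.

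Since $\Sigma$ has finite dimension, it is enough to prove the following. If $\epsilon$ is a finite sum of evaluation functionals at points of $\Delta\cap(U\times U)$, and $\epsilon$ vanishes on $\Sigma$, then $\epsilon(\id\otimes\,\Omega)=0$.

View $\epsilon$ as a $(0,\nu)$-current with values in the dual of $W'(c)$. By Serre duality and Hodge theory on $Y'$, we have $\epsilon=\dbar\beta$ for a current $\beta$ which is smooth away from the given points. For $T$ large, \eqref{e:sT} and Lemma \ref{l:three}(3) give
\[
 |\epsilon(\id\otimes\,\Omega)|=|\epsilon(\chi_Ts_T)|
 =\Bigl|\int\dbar\chi_T\wedge s_T\wedge\beta\Bigr|\leq Be^{(g+Cr+C(N+1)-c)T}.
\]
This tends to $0$ if $C_2$ is large enough, which proves the claim.

By the K\"unneth formula, $\Sigma=\cA_c(V)\otimes H^0(X',K_{X'}\otimes E'^\vee(c))$. The second factor is contained in $H^0(X,K_X\otimes E^\vee(cH))$. The sections $\Omega|_\Delta$ generate $K_U^2$, and $U$ is affine. So we can write $1=\sum_\Omega\zeta_\Omega\,\Omega|_\Delta$, with $\zeta_\Omega\in H^0(X,K_X^{-2}(a'H))$ and $a'=a'(X,H)$. Multiplying the second factors by $\zeta_\Omega$ and summing over $\Omega$, we obtain a dual system of size $2c+a'$.

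\subsubsection{The general case}

Let $0\to V_1\to V\xrightarrow{p}V_2\to0$ be exact, with $V_1$ simple of rank $r_1$. Suppose that $(s'_j,t'_j)$ and $(s_i,t_i)$ are dual systems for $V_1$ and $V_2$, of sizes $d_1$ and $d_2$. Let $c\leq C_1r_1(N+1)$ be the shift given by Theorem \ref{t:van} for $V_1$.

The obstruction to lifting $s_i\in\cA_{a_i}(V_2)$ lies in $H^1(X',K_{X'}\otimes E_1'(a_i))$, and it vanishes after the shift by $c$. So $s_i$ lifts to some $\widetilde s_i\in\cA_{a_i+c}(V)$. The map $\varsigma=\sum\widetilde s_i\otimes t_i$ is an $\cO_X$-linear section of $p$, and it sends $E_2$ into $E((d_2+c)H)$. Since $E\cap V_1=E_1$, the map $\id-\varsigma p$ sends $E$ into $E_1((d_2+c)H)$. Therefore
\[
 \id_V=\sum_i\widetilde s_i\otimes(t_i\circ p)+\sum_js'_j\otimes\bigl(t'_j\circ(\id-\varsigma p)\bigr)
\]
is a dual system of size $d_1+d_2+c$. We have $d_1+c\leq Cr_1(N+1)$, with $C$ independent of $V_2$. Proposition \ref{p:dual} follows by induction on the length. \qed

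\subsection{Proofs of Theorems \ref{t:gen} and \ref{t:pres}}\label{s:end}

Suppose that $H$ is ample. Write $1$ as a finite sum of products of a section of $K_X^{-1}(aH)$ and a section of $K_X(aH)$, for some $a=a(X,H)$. This removes the canonical bundle from Proposition \ref{p:dual}. We obtain $s_i$ and $t_i$ as in Theorem \ref{t:pres}, and we may take the $s_i$ linearly independent. A suitable choice of at most $r$ of the $t_i$ gives an injection $E(dH)\to\cO_X(2dH)^r$. This proves the bound on $m$.

Put $\Pi_{ij}=t_i(s_j)$ and $A_{ij}=t_i(\nabla s_j)$. These have the stated pole orders, because $E$ has pole order at most $N$. The identity $\sum s_i\otimes t_i=\id$ gives $\Pi^2=\Pi$ and $\Pi A=A$. The map $v\mapsto(t_i(v))_i$ identifies $V$ with the image of $\Pi$, and it carries $\nabla$ to $\Pi\,d+A$. This proves Theorem \ref{t:pres}.

Now let $H$ be arbitrary. By Bertini's theorem, there are finitely many divisors $H^{(j)}\in|L(-H)|$, with empty intersection, such that each $D_j=H+H^{(j)}$ is a reduced simple normal crossing divisor. They are chosen independently of $V$, and $\cO_X(D_j)\simeq L$. The localization $V(*D_j)$ belongs to $\Mero(X,D_j,r,N)$, and its Deligne--Malgrange lattice is again $E$. By Theorem \ref{t:pres} for $(X,D_j)$, the sheaf $E\otimes L^k$ is generated by global sections on $X\setminus D_j$ for all $k\geq C(X,D_j)r(N+1)$. These open sets cover $U$, which proves Theorem \ref{t:gen}. \qed

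\section{Holonomic modules over the Weyl algebra}\label{s:weyl}

We prove Corollary \ref{c:weyl}. The first step is a known reduction to flat bundles; see \cite[\S3.2]{AGM}.

Let $M\neq0$ be holonomic of multiplicity $e$, with a good filtration $F$. The support of $\operatorname{gr}M$ is a cone of dimension $n$ in $\C^{2n}$. The symplectic group acts transitively on $\PP^{2n-1}$. By Kleiman's transversality theorem, a linear symplectic change of the generators $x_i,\partial_i$ makes this cone meet $\{x=0\}$ only at the origin. Such a change preserves the Bernstein filtration. Now $\operatorname{gr}M$ is a finite $\C[x]$-module of rank $e$, so $M$ is a flat bundle of rank $e$ on $\mathbb A^n$.

The Rees module of $F$ defines a lattice $\cL$ on $(\PP^n,H)$, where $H$ is the hyperplane at infinity. The inclusions $\partial_iF_k\subset F_{k+1}$ give $\nabla_{\partial_i}\cL\subset\cL(H)$. Near $H$, the logarithmic vector fields are generated by the $x_j\partial_i$. Hence $\cL$ has pole order at most $2$.

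Apply Theorem \ref{t:pres} with $r=e$ and $N=2$. We get generators $s_1,\ldots,s_m$ of $M$, with $m\leq C_ne^{n+1}$, and relations
\[
 s_j=\sum_i\Pi_{ij}s_i,\qquad\partial_as_j=\sum_iA_{ij}(\partial_a)s_i
\]
of degree at most $C_ne$. Let $M'$ be the $A_n$-module defined by these generators and relations. As a $\C[x]$-module, $M'$ is a quotient of $\C[x]^m/(1-\Pi)\C[x]^m$, and the latter maps isomorphically onto $M$. So $M'\simeq M$.

For bounded $e$, the relation matrices lie in a vector space of finite dimension. The cokernel of the tautological matrix is then a coherent family containing all these modules. Conversely, by generic freeness, a coherent family over a base of finite type has a finite stratification on which a good filtration has flat graded module. Only finitely many Hilbert polynomials occur, so the multiplicities are bounded. \qed

\section{Optimality}\label{s:ex}

\begin{prop}
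Let $r,N\geq2$, and let $H\subset\PP^n$ be a hyperplane. There is $V\in\Mero(\PP^n,H,r,N)$ with the following properties.
\begin{itemize}
\item Let $\cL$ be any lattice of $V$ of pole order at most $N$ and degree at most $0$. If $\cL(k)$ is generically generated by global sections, then $k>\frac12(r-1)(N-1)-1$.
\item If $n=1$ and the map in Theorem \ref{t:van} is zero for $q=1$ and $k=0$, then $c>\frac12(r-1)(N-1)$.
\end{itemize}
\end{prop}

\begin{proof}
On $\mathbb A^n$, take the generalized Airy connection with basis $e_0,\ldots,e_{r-1}$ and
\[
 \nabla e_j=e_{j+1}\,dx_1\quad(j<r-1),\qquad\nabla e_{r-1}=x_1^{r(N-1)-1}e_0\,dx_1 .
\]
The lattice $\bigoplus\cO(-j(N-1)H)e_j$ has pole order at most $N$. By restricting to a general line, we may assume that $n=1$. Write $x=x_1$.

Put $\epsilon_j=x^{-j(N-1)}e_j$ for $0\leq j<r$, and extend this to $j\in\mathbb Z$ by $\epsilon_{j+r}=x^{-1}\epsilon_j$. The operator $x^{1-N}\nabla_{\partial_x}$ sends $\epsilon_j$ to $\epsilon_{j+1}$ plus a constant multiple of $\epsilon_{j+rN}$. A lattice of pole order at most $N$ is stable under this operator. Its completion at $\infty$ is therefore spanned by the $\epsilon_j$ with $j\geq j_0$, for some $j_0$.

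Write $j_0=lr+j_1$ with $0\leq j_1<r$. Then $\cL=\bigoplus\cO(-k_j)e_j$, where $k_j=j(N-1)+l+1$ for $j<j_1$ and $k_j=j(N-1)+l$ for $j\geq j_1$. The condition $\sum k_j\geq0$ gives $k_{r-1}>\frac12(r-1)(N-1)-1$. Generic generation requires $k\geq k_{r-1}$.

On a curve, the map in Theorem \ref{t:van} is surjective for $q=1$. If it is zero, then $H^1(\PP^1,K\otimes E(c))=0$. Taking $\cL=E$, we get $c\geq k_{r-1}+1$.
\end{proof}

Finally, let $X$ be a curve of genus $g_X\geq2$, and let $H=\emptyset$. Let $V$ be the $(r-1)$-st symmetric power of the flat bundle of rank two attached to a projective structure on $X$. It has a quotient line bundle of degree $-(r-1)(g_X-1)$. So $V\otimes L^k$ can be generated by global sections only if $k\deg L\geq(r-1)(g_X-1)$. Thus a bound linear in $r$ is needed already for $N=0$.

\end{document}
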